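\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\dist{\operatorname{dist}}
\def\sgn{\operatorname{sgn}}
\def\supp{\operatorname{supp}}

\begin{document}

\title{Caustics and cancellation in travel time tomography: counterexamples without trapped rays}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of a Riemannian metric with no trapped geodesics from its lens data, and the linearized problem of inverting the geodesic X-ray transform $I$. On a sphere with three holes, we construct nontrapping metrics which have the same lens data but are not related by any isometry fixing the boundary. This disproves the lens rigidity conjecture for nontrapping manifolds in its general form, where the boundary need not be convex. The same surface carries a nontrapping metric for which $I$ has an infinite-dimensional kernel. We then use this surface to build a nontrapping metric with strictly convex boundary on the three-dimensional ball, for which a discontinuous function has smooth X-ray transform. Although these data are overdetermined, they satisfy no Sobolev or H\"older stability estimate.
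\end{abstract}

\section{Introduction}

Travel time tomography seeks a metric $g$ on a compact manifold $M$ from observations of geodesics at $\partial M$. For each entering ray one records where, in what direction and after how long it comes out. These are the \emph{lens data}, and $g$ is \emph{lens rigid} if they determine it up to an isometry fixing $\partial M$. Linearizing in a conformal class leads to the X-ray transform $I$, which integrates a function along the rays. If some geodesics never leave $M$, rigidity can fail, as the examples of Croke and Kleiner \cite{ck} show. It has been conjectured that trapping is the only obstruction, so that every nontrapping manifold is lens rigid; see Stefanov and Uhlmann \cite{su09}, where no convexity of the boundary is assumed.

The conjecture is known under various additional hypotheses. Pestov and Uhlmann \cite{pu} proved it for simple surfaces. Guillarmou, Mazzucchelli and Tzou \cite{gmt} treated nontrapping surfaces without conjugate points, allowing a nonconvex boundary. For real-analytic metrics there are results of Vargo \cite{va} and of Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite{ggj}. In dimensions three and higher, under a convex foliation condition, Uhlmann and Vasy \cite{uv} proved injectivity and stability for $I$, and Stefanov, Uhlmann and Vasy \cite{suv} proved lens rigidity. For surfaces with convex boundary, see also the preprint \cite{al}.

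The main difficulty is caused by caustics. They add terms to the normal operator which are not pseudodifferential, called \emph{artifacts}. In linearized seismic imaging with one source and fold caustics, Nolan \cite{no} and Felea \cite{fe} found an artifact as strong as the true image. Felea and Greenleaf \cite{fg} showed that it is half an order weaker for the overdetermined marine data set. The theory of $I$ has developed along similar lines. On surfaces, singularities at conjugate points can cancel, by work of Stefanov and Uhlmann \cite{su12} and of Monard, Stefanov and Uhlmann \cite{msu}. That cancellation holds modulo smooth functions and does not produce a kernel. In higher dimensions the data are overdetermined, and stability persists under nondegeneracy conditions on the caustics \cite{su12,hu}; see also \cite{bz}. To our knowledge, it has remained open whether $I$, with complete data, is stable on every nontrapping manifold of dimension at least three with strictly convex boundary.

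We answer both questions in the negative. Theorem \ref{two} gives any prescribed finite number of inequivalent nontrapping metrics on a sphere with three holes, all with the same lens data. It also gives a nontrapping metric for which $I$ annihilates an infinite-dimensional space of test functions. In particular, the hypothesis on conjugate points in \cite{gmt} cannot be removed. Theorem \ref{three} gives a nontrapping three-dimensional ball with strictly convex boundary on which a jump discontinuity can be invisible in the singularities of the data. \emph{Thus the absence of trapped rays does not ensure uniqueness, and even with a convex boundary and overdetermined data it does not ensure stability.} Our examples of nonuniqueness are two-dimensional and have nonconvex boundary. We do not decide uniqueness for strictly convex boundaries, or in higher dimensions.

Our examples contrast with the mechanism behind the gain in \cite{fg}. There a covector is probed by a one-parameter family of experiments, and only isolated members of the family contribute to a given false covector. Here, \emph{every} ray probing the perturbation should produce the same few artifacts, which can then cancel it. The round sphere does this, since odd functions integrate to zero over great circles, but all of its geodesics are trapped. To cancel a perturbation at a point against one at the antipode, however, only half of each great circle is needed. We therefore cut away almost half of the sphere. Some closed geodesics survive, in the directions where the choice of half changes. We perturb the metric so that these drift by an exact rotation on each circuit and eventually escape. This spoils the antipodal cancellation along them, but for the difference of a perturbation and its rotated copy, the contributions of successive circuits telescope.

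The ingredients are classical: Funk's observation about odd functions and Zoll's metrics of revolution \cite{be}, and Abel inversion as in the Herglotz--Wiechert method \cite{psu}.

In \S2 we give the definitions and a regularity property of weighted X-ray transforms. \S3 describes the two kinds of metrics of revolution that we need. The surface is constructed in \S4, where we prove that it is nontrapping and classify the geodesics near its two foci. Nonuniqueness is proved in \S5, and the three-dimensional example is given in \S6.

\section{Lens data and the X-ray transform}

Let $(M,g)$ be a smooth compact Riemannian manifold with boundary, with interior $M^\circ$ and unit sphere bundle $SM$. We regard $M$ as a domain in a closed manifold. All geodesics, including great circles, are parametrized with unit speed. A \emph{maximal geodesic} of $M$ is the restriction of a complete geodesic $\gamma$ to a component $J$ of $\gamma^{-1}(M)$.

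\begin{definition}
$(M,g)$ is \emph{nontrapping} if every maximal geodesic has finite length. Its \emph{X-ray transform} is then $If(\gamma)=\int_Jf(\gamma(t))\,dt$.
\end{definition}

By compactness, either the lengths of the maximal geodesics are bounded, or some geodesic lies in $M$ for all $t\in\R$.

\begin{definition}\label{lens}
Two nontrapping metrics which agree near $\partial M$ have the \emph{same lens data} if the following holds for each unit vector based on $\partial M$. The two geodesics with that initial vector remain in $M$ for the same time, and they have the same position and velocity whenever either is on $\partial M$.
\end{definition}

For a nonconvex boundary, some authors stop a geodesic at its first contact with $\partial M$, and others when it leaves $M$. Definition \ref{lens} implies equality of the data under both conventions.

Suppose now that $M$ is nontrapping and $\partial M$ is strictly convex. The geodesics meeting $M^\circ$ are parametrized by the manifold $\mathcal G$ of strictly inward unit vectors at $\partial M$. Those meeting a compact subset of $M^\circ$ form a compact subset of $\mathcal G$. For $W\in C^\infty(SM)$, put
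\[
I_WF(\gamma)=\int W(\gamma(t),\dot\gamma(t))\,F(\gamma(t))\,dt .
\]

\begin{proposition}\label{wf}
$I_W$ extends continuously to $\mathcal E'(M^\circ)$. If $\xi(v)\ne0$ whenever $(p,\xi)\in WF(F)$ and $(p,v)\in\supp W$, then $I_WF\in C_c^\infty(\mathcal G)$.
\end{proposition}

\begin{proof}
$I_W$ is the pullback by the submersion $(\gamma,t)\mapsto\gamma(t)$, followed by multiplication by $W$ and integration in $t$. After the first two steps we have a compactly supported distribution. Every covector in its wave front set has $dt$-component $\xi(\dot\gamma(t))\neq0$, so its integral in $t$ is smooth \cite[\S8.2]{ho}.
\end{proof}

\section{Metrics of revolution}

Let $g_\circ$ be the round metric on $S^2\subset\R^3$. Distances on $S^2$ always refer to $g_\circ$. Write $z=x_3$ for the height, $\varphi$ for the longitude, and $R_\beta$ for the rotation $\varphi\mapsto\varphi+\beta$. Let $h=(1-z^2)u$, where $u\in C^\infty([-1,1])$ vanishes near $0$ and $|h|<1$. Then
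\[
g[h]=\frac{(1+h(z))^2}{1-z^2}\,dz^2+(1-z^2)\,d\varphi^2=g_\circ+u\,(2+h)\,dz^2
\]
is a smooth metric on $S^2$, and it is round near the equator. Its geodesics satisfy
\[
(1-z^2)\dot\varphi=L,\qquad (1+h)^2\dot z^2=w^2-z^2,\qquad w=\sqrt{1-L^2},
\]
where $L$ is the Clairaut constant.

An \emph{arch} is the part of a geodesic between consecutive transversal crossings of the equator. By the equations above, an arch in the hemisphere $\{\pm z>0\}$ has length $\pi+\ell$ and changes the longitude by $\pi+\beta$ modulo $2\pi$, where
\begin{equation}\label{arch}
\ell=2\int_0^w\frac{h(\pm z)\,dz}{\sqrt{w^2-z^2}},\qquad
\beta=2L\int_0^w\frac{u(\pm z)\,dz}{\sqrt{w^2-z^2}} .
\end{equation}
The angle at which it crosses the equator is determined by $L$. Hence a geodesic which agrees with a great circle $c(t)$ at the beginning of an arch agrees with
\begin{equation}\label{law}
R_\beta\,c(t-\ell)
\end{equation}
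at its end. Each agreement persists as long as the geodesic stays where the metric is round.

We first show that $\beta$ and $\ell$ can be prescribed through a generating function.

\begin{proposition}\label{abel}
Let $H_+,H_-\in C_c^\infty((0,1))$, extended by zero. There is a function $h=(1-z^2)u$, with $u$ smooth and vanishing near $0$, such that for small $\alpha>0$ the arches of $g[\alpha h]$ in $\{\pm z>0\}$ have
\begin{equation}\label{gen}
\beta=\alpha\,\sgn(L)\,H_\pm'(|L|),\qquad
\ell=\alpha\big(|L|H_\pm'(|L|)-H_\pm(|L|)\big).
\end{equation}
\end{proposition}

\begin{proof}
The two hemispheres are independent, so we treat $z>0$ and write $H=H_+$. Put $\lambda=\sqrt{1-w^2}$ and $U(w)=H'(\lambda)/(2\lambda)$, so that $U\in C_c^\infty((0,1))$. Abel's equation $\int_0^wu(z)(w^2-z^2)^{-1/2}dz=U(w)$ has the solution
\[
u(z)=\frac2\pi\frac{d}{dz}\int_0^{\pi/2}z\sin s\;U(z\sin s)\,ds,
\]
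which is smooth on $[0,1]$ and vanishes near $0$. By (\ref{arch}), this gives the formula for $\beta$. It also gives
\[
\alpha^{-1}\ell-\lambda H'(\lambda)=2\int_0^wu(z)\sqrt{w^2-z^2}\,dz .
\]
The $w$-derivative of the right side is $2wU(w)=-\frac d{dw}H(\lambda)$. Both the right side and $H(\lambda)$ vanish for small $w$, so the right side equals $-H(\lambda)$.
\end{proof}

The second kind of metric is due to Zoll \cite[Ch.~4]{be}. Put $P=(1,0,0)$.

\begin{proposition}\label{zoll}
Let $0<r<1$. There are metrics $g_*$ on $S^2$, arbitrarily close to $g_\circ$ in $C^\infty$ and equal to it outside the two discs of radius $r$ about $\pm P$, with the following properties. The curvature is not identically $1$ in either disc. A geodesic which enters one disc along a great circle $c(t)$ next crosses the other disc, and leaves it along the same parametrized great circle $c(t)$.
\end{proposition}

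\begin{proof}
Use $g[h]$ with $x_1$ in place of $z$. Take $h$ small, odd, not identically zero, and supported in $\{\cos r<|x_1|<1\}$. By (\ref{arch}), consecutive arches have opposite values of $\beta$ and of $\ell$, so the second property follows from (\ref{law}). In polar coordinates $(\rho,\theta)$ about either pole, the metric is $ds^2+\sin^2\rho\,d\theta^2$ with $ds=(1+h)\,d\rho$. Curvature $1$ throughout the disc would force $\sin\rho=\sin s$, and hence $h=0$.
\end{proof}

\section{Caustics on a sphere with three holes}

We use the polar coordinates
\[
x=(\cos\rho,\ \sin\rho\cos\theta,\ \sin\rho\sin\theta).
\]
Each $\theta\in\R/2\pi\mathbb Z$ labels a half great circle from $P$ to $-P$, with Clairaut constant $\cos\theta$. Consider the arcs
\[
A_1=[-\tfrac\pi3,\tfrac\pi6],\qquad A_2=[\tfrac\pi3,\tfrac{2\pi}3],\qquad A_3=[\tfrac{7\pi}6,\tfrac{4\pi}3].
\]
Their translates by $\pi$ are exactly the closures of the three gaps between them. Let $d(\theta)$ be the distance to the nearest of the six endpoints, taken negative inside the $A_j$ and positive in the gaps. Then
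\begin{equation}\label{odd}
d(\theta+\pi)=-d(\theta).
\end{equation}

Fix $\delta=1/100$ and $\chi\in C^\infty(\R)$ with $\chi(t)=0$ for $t\le-\delta$ and $\chi(t)+\chi(-t)=1$. Choose $H_{j,\pm}\in C_c^\infty((0,1))$ such that
\begin{equation}\label{H}
H_{j,\pm}(|\cos\theta|)=|\cos\theta|\,\chi(d(\theta))
\quad\text{if }\dist(\theta,A_j)\le5\delta\text{ and }\pm\sin\theta>0 .
\end{equation}
This is possible for the following reasons. For $j=1,3$ and each sign, $|\cos\theta|$ is a coordinate on the set in question. For $j=2$, the right side is invariant under $\theta\mapsto\pi-\theta$. Finally, it vanishes near $\theta=0$ and $\theta=\pi/2$, where $|\cos\theta|$ is $1$ or $0$.

Let $h_j$ be the function given by Proposition \ref{abel} for $H_{j,\pm}$. Fix $z_0\in(0,\frac1{10})$ so that every $h_j$ vanishes for $|z|\le z_0$. Take cutoffs $\psi_j(\theta)$ with disjoint supports, equal to $1$ where $\dist(\theta,A_j)\le5\delta$, and define
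\[
g=g_\circ+\sum_{j=1}^3\psi_j(\theta)\big(g[\alpha h_j]-g_\circ\big).
\]
This metric is round near $\pm P$, is smooth on $S^2$, and differs from $g_\circ$ by $O(\alpha)$ in each $C^k$ norm. Moreover,
\begin{equation}\label{Oj}
g=g[\alpha h_j]\quad\text{on}\quad O_j=\{|z|<z_0\}\cup\{\dist(\theta,A_j)<5\delta\}.
\end{equation}

Let $D(r)$ be the union of the closed discs of radius $r$ about $P$ and $-P$. For small $\eta>0$, choose a compact domain $\Sigma\subset S^2$ with smooth boundary such that
\begin{equation}\label{Sigma}
D(\eta/2)\cup\{d\le3\delta\}\ \subset\ \Sigma\ \subset\ D(\eta)\cup\{d\le4\delta\}.
\end{equation}
The complements of the two outer sets consist of three nested pairs of rectangles in $(\rho,\theta)$. We may therefore take $\Sigma$ to be the complement of three open discs with disjoint closures.

The order of the remaining choices matters. We fix an integer $m\ge2$, then take $\eta$ small and choose $\Sigma$, and then take $\alpha\ll\eta$ small depending on $m$ and $\Sigma$. Constants denoted by $C$ do not depend on $\eta$ or $\alpha$. The open sets $O_j$ cover the compact set $\Sigma$, and each $g[\alpha h_j]$ is rotation invariant. Thus, for small $\alpha$,
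\begin{equation}\label{kill}
R_{\pm\alpha}^*\,g=g\quad\text{near }\Sigma .
\end{equation}

\begin{definition}
Let $\gamma$ be a geodesic of $(S^2,g)$ with $\gamma(t)\in D(\eta)$. Write $(\dot\gamma_2(t),\dot\gamma_3(t))$ as a positive multiple of $(\cos\theta,\sin\theta)$. The \emph{offset} of $\gamma$ at time $t$ is $a(t)=d(\theta)$.
\end{definition}

By (\ref{odd}), the offset changes sign under time reversal and under the antipodal map. If $\gamma(0)$ is within distance $r\le\eta$ of $\pm P$, we compare $\gamma$ with the great circle
\[
\sigma(t)=\pm P\cos t+(0,\cos\theta,\sin\theta)\sin t .
\]
Its height is $\sin\theta\sin t$. The function $d$ equals $a(0)$ on $\sigma((0,\pi))$ and $-a(0)$ on the other half. Smooth dependence for the geodesic equation gives, for each fixed $T$,
\begin{equation}\label{close}
|\gamma(t)-\sigma(t)|+|\dot\gamma(t)-\dot\sigma(t)|\le C_T(r+\alpha),\qquad |t|\le T .
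\end{equation}
We also note that $|\sin\theta|>\frac13$ and $|\cos\theta|>\frac13$ whenever $|d(\theta)|\le5\delta$.

The metric has two exact focusing properties.

\begin{proposition}\label{focus}
Let $\gamma$ be a geodesic of $(S^2,g)$ with $\gamma(0)\in D(\eta)$.

(i) If $a(0)\le-\frac32\delta$, then $\gamma(t+\pi)=-\gamma(t)$ for $|t|\le z_0/2$.

(ii) If $|a(0)|\le\frac92\delta$, then $\gamma(t+2\pi)=\tau\gamma(t)$ for $|t|\le z_0/2$. Here $\tau=R_{\alpha\sgn L}$, and $L\neq0$ is the Clairaut constant at time $0$.
\end{proposition}

\begin{proof}
In both cases $\dist(\theta,A_j)\le\frac92\delta$ for some $j$. Hence $\sigma([-z_0/2,\pi+z_0/2])$ lies in a fixed compact subset of $O_j$. By (\ref{Oj}) and (\ref{close}), $\gamma$ is a geodesic of $g[\alpha h_j]$ on this interval.

If $|\sin\theta|\le z_0/2$, we are in case (i). Then $\gamma$ stays in the round zone $\{|z|<z_0\}$ on this interval, and the conclusion is immediate.

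Otherwise $\gamma$ crosses the equator transversally at times close to $0$ and $\pi$, and between them it makes one arch in the hemisphere given by the sign of $\sin\theta$. Since $L=\pm\cos\theta+O(\eta)$ and $|\sin\theta|>z_0/2$, we have $|L|=|\cos\theta'|$ for some $\theta'$ with $|\theta'-\theta|<\delta/2$ and $\sin\theta'\sin\theta>0$.

In case (i), $d(\theta')<-\delta$. By (\ref{H}), the relevant function $H_{j,\pm}$ vanishes near $|L|$. Thus $\beta=\ell=0$, and (\ref{law}) gives the conclusion.

In case (ii), the same reasoning applies to the next half circle, whose label $\theta+\pi$ is within $\frac92\delta$ of another arc $A_i$. So $\gamma$ makes a second arch, for the metric $g[\alpha h_i]$, in the opposite hemisphere and with the same $L$. Since $|d(\theta')|<5\delta$, equations (\ref{odd}) and (\ref{H}) give
\[
H_{j,\pm}(\lambda)+H_{i,\mp}(\lambda)=\lambda\quad\text{for }\lambda\text{ near }|L| .
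\]
By (\ref{gen}), the two values of $\beta$ add up to $\alpha\sgn L$, and the two values of $\ell$ add up to zero. Now apply (\ref{law}) twice.
\end{proof}

The rotation in (ii) accumulates, and this drives the geodesic out of $\Sigma$.

\begin{proposition}\label{drift}
In case (ii) above, suppose that $\Gamma=\gamma([-\frac\pi2,\frac{3\pi}2])$ lies in $\Sigma$. Let $J$ be the component of $0$ in $\gamma^{-1}(\Sigma)$. Then, for $n\in\mathbb Z$,
\begin{equation}\label{per}
\gamma(t+2\pi n)=\tau^n\gamma(t)\quad\text{whenever }t,\ t+2\pi n\in J .
\end{equation}
There are integers $n_\pm$, with $1/\alpha<\pm n_\pm<2/\alpha$, such that each $\tau^{n_\pm}\Gamma$ contains a point at distance more than $\frac14$ from $\Sigma$. Consequently, every element of $J$ has the form $t+2\pi n$ with $t\in[-\frac\pi2,\frac{3\pi}2]$ and $|n|<2/\alpha$.
\end{proposition}

\begin{proof}
By (\ref{kill}), $\tau\gamma(t)$ is a geodesic for $t$ in a neighborhood of $J$. It agrees with $\gamma(t+2\pi)$ near $t=0$, and hence on all of $J$. Iteration gives (\ref{per}).

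By (\ref{close}), $\Gamma$ meets the equator within $C\eta$ of $P$ and within $C\eta$ of $-P$. The point $E=(0,-1,0)$ lies on the equator, halfway between $P$ and $-P$. It has $d=\pi/6$, so its distance from $\Sigma$ exceeds $\frac13$. Under rotation in either direction, one of the two crossing points reaches $E$ after an angle $\frac\pi2+O(\eta)$. Approximating this angle by a multiple of $\alpha$ gives $n_\pm$. The last assertion follows from (\ref{per}), since $J$ is an interval.
\end{proof}

\begin{proposition}\label{nontrap}
$(\Sigma,g)$ is nontrapping.
\end{proposition}

\begin{proof}
Suppose that $\gamma(\R)\subset\Sigma$. The set $\Sigma\setminus D(\eta)$ is covered by the three disjoint compact sets
\[
\{\dist(\theta,A_j)\le4\delta,\ \eta\le\rho\le\pi-\eta\}.
\]
Each of them lies in an open hemisphere, and so contains no great circle. By compactness, for small $\alpha$ none of them contains a $g$-geodesic of length $2\pi$. We may therefore assume that $\gamma(0)\in D(\eta)$.

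Both $\gamma(\pi/2)$ and $\gamma(-\pi/2)$ lie in $\Sigma$. Hence (\ref{Sigma}) and (\ref{close}) give $|a(0)|\le4\delta+C\eta\le\frac92\delta$. Proposition \ref{drift} now says that $J=\R$ is bounded, a contradiction.
\end{proof}

All perturbations will be supported in the much smaller set $B=D(m\alpha)$. The geodesics meeting it are of two kinds.

\begin{proposition}\label{types}
There are an integer $N$ and a constant $c_0>0$, independent of $\alpha$, such that every maximal geodesic $\gamma:J\to\Sigma$ meeting $B$ is of one of the following types.

\emph{Type I.} The set $\gamma^{-1}(B)$ is the union of $V_-$ and $V_+$, where
\[
V_\pm=\{t\in J:\ \gamma(t)\in B,\ \pm a(t)>2\delta\},
\]
and $V_+=V_-+\pi$. For $t\in V_-$ we have $\gamma(t+\pi)=-\gamma(t)$. The interval $[t-\frac\eta4,t+\pi+\frac\eta4]$ lies in $J$, and on it $\dist(\gamma,\partial\Sigma)\ge c_0$.

\emph{Type II.} After a translation of time, $\gamma(0)\in B$ and $|a(0)|\le2\delta$. With $T=2\pi(N+2)$, the interval $[-T,T]$ lies in $J$, and on it $\dist(\gamma,\partial\Sigma)\ge c_0$. Proposition \ref{drift} applies, and
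\begin{equation}\label{miss}
\tau^n\Gamma\cap B=\emptyset\quad\text{for }N\le|n|\le2/\alpha .
\end{equation}
In particular, $\gamma^{-1}(B)\subset(-2\pi N,\,2\pi N-\frac\pi2)$.
\end{proposition}

\begin{proof}
Suppose first that $|a(t)|>2\delta$ whenever $\gamma(t)\in B$. Let $t\in V_-$, and translate it to $0$. By (\ref{Sigma}), the arc $\sigma([-\frac\eta4,\pi+\frac\eta4])$ lies in a compact subset of $\Sigma^\circ$ independent of $\alpha$. By (\ref{close}), $\gamma$ is within $C\alpha$ of this arc, which gives the assertion about the interval. Proposition \ref{focus}(i) gives $\gamma(\pi)=-\gamma(0)$ and $a(\pi)=-a(0)$. Thus $V_-+\pi\subset V_+$, and time reversal gives the opposite inclusion.

In the remaining case we may assume that $\gamma(0)\in B$ and $|a(0)|\le2\delta$. Then $\Gamma$ is within $C\alpha$ of $\sigma$, along which $|z|\ge\frac13|\sin t|$. So the points of $\Gamma$ with $|z|\le m\alpha$ lie within $C\alpha$ of $\pm P$. The rotation $\tau$ preserves $z$, and $B\subset\{|z|\le m\alpha\}$. Therefore $\tau^n\Gamma$ can meet $B$ only if $\dist(n\alpha,\pi\mathbb Z)\le(C+m)\alpha$. This proves (\ref{miss}) for any fixed $N>C+m$ and small $\alpha$.

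Finally, the whole circle $\sigma$ lies in $\{d\le2\delta\}\cup\{\pm P\}$, a compact subset of $\Sigma^\circ$. The assertion about $[-T,T]$ follows from (\ref{close}). The last statement follows from (\ref{miss}) and Proposition \ref{drift}.
\end{proof}

\section{Nonuniqueness in the two-dimensional case}

\begin{theorem}\label{two}
Let $m\ge2$. There is a smooth compact domain $\Sigma\subset S^2$, the complement of three discs, with the following properties.

(a) $\Sigma$ carries a smooth nontrapping metric $g$ whose X-ray transform vanishes on an infinite-dimensional subspace of $C_c^\infty(\Sigma^\circ)$.

(b) $\Sigma$ carries smooth nontrapping metrics $g_0,\dots,g_{m-1}$ which agree near $\partial\Sigma$ and have the same lens data. No two of them are related by an isometry fixing $\partial\Sigma$ pointwise.

All these metrics may be taken arbitrarily close to the round metric in $C^\infty$.
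\end{theorem}

We take $\Sigma$ and $g$ from \S4. The linear cancellation is stated for time-dependent functions, since that form will be needed in \S6.

\begin{proposition}\label{cancel}
Let $b$ be continuous on $S^2\times\R$ and supported in $D(\alpha/3)\times\R$, with $b(-x,t+\pi)=-b(x,t)$. Then, for every maximal geodesic $\gamma:J\to\Sigma$ of $g$,
\[
\int_Jb(\gamma(t),t)\,dt=\int_Jb(R_\alpha\gamma(t),t)\,dt .
\]
\end{proposition}

\begin{proof}
Both integrands vanish unless $\gamma(t)\in B$. The hypotheses are unchanged by a translation of time, and they imply that $b$ has period $2\pi$ in $t$.

If $\gamma$ is of Type I, then each integrand takes opposite values at $t\in V_-$ and at $t+\pi\in V_+$. Both integrals are therefore zero.

If $\gamma$ is of Type II, both integrands vanish for $t\in J$ with $|t|\ge2\pi N$. By (\ref{per}), for one choice of sign we have $R_\alpha\gamma(t)=\gamma(t\pm2\pi)$ when $|t|\le2\pi(N+1)$. The second integral is then
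\[
\int_{|t|\le2\pi(N+1)}b(\gamma(t\pm2\pi),t\pm2\pi)\,dt,
\]
which equals the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Let $f_0$ be any smooth odd function supported in $D(\alpha/3)$, and put $f=f_0-f_0\circ R_\alpha$. The two terms have disjoint supports, so the map $f_0\mapsto f$ is injective. Proposition \ref{cancel} gives $If=0$. Together with Proposition \ref{nontrap}, this proves (a). The cancellations take place within segments lying in $\Sigma^\circ$, so $f$ also integrates to zero between any two contacts with $\partial\Sigma$.

For (b), let $g_*$ be given by Proposition \ref{zoll} with $r=\alpha/3$, and set
\[
g_k=g+(R_{k\alpha})_*(g_*-g_\circ),\qquad 0\le k\le m-1 .
\]
Thus $g_k$ differs from $g$ only in the two discs $R_{k\alpha}D(\alpha/3)$, which we call its \emph{caps}. The $2m$ caps are disjoint, and they are at distance at least $2\alpha/3$ from the complement of $B$. By (\ref{kill}),
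\begin{equation}\label{shift}
R_\alpha^*\,g_{k+1}=g_k\quad\text{near }\Sigma .
\end{equation}
With $\alpha$ fixed, we take $g_*$ so close to $g_\circ$ that geodesics of $g$ and $g_k$ with the same initial vector stay within $\alpha/3$ of each other, in position and velocity, for times up to $2T$.

Let $\gamma:J\to\Sigma$ be a maximal geodesic of $g$, and fix a time at which it is on $\partial\Sigma$. Let $\gamma^k$ be the geodesic of $g_k$ which starts at that time with the same position and velocity. If $\gamma$ does not meet $B$ afterwards, then every $\gamma^k$ equals $\gamma$. Otherwise we use Proposition \ref{types}.

Suppose that $\gamma$ is of Type I. Let $t_1$ be the first point of a component of $V_-$, and put $J_1=[t_1-\frac\eta4,t_1+\pi+\frac\eta4]$. By (\ref{close}), the intervals obtained in this way are disjoint. They cover $\gamma^{-1}(B)$ and contain no contact with $\partial\Sigma$.

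Assume that $\gamma^k=\gamma$ at the start of $J_1$, and let $c$ be the great circle followed by $\gamma$ there. By Proposition \ref{focus}(i), $\gamma$ follows $c$ at the end of $J_1$ as well. If $c$ does not enter the first cap of $g_k$, it does not enter the antipodal one either, and $\gamma^k=\gamma$ on $J_1$. Otherwise $\gamma^k$ leaves the first cap along a great circle $c'$ within $C\alpha$ of $c$. The $g$-geodesic which agrees with $c'$ near $t_1$ has offset at most $-\frac32\delta$. By Proposition \ref{focus}(i), it agrees with $c'$ again near $t_1+\pi$.

Hence $\gamma^k$ reaches the second cap with the same position, velocity and time as it would on the Zoll sphere $(S^2,(R_{k\alpha})_*g_*)$. By Proposition \ref{zoll}, it leaves along $c$. So $\gamma^k=\gamma$ at the end of $J_1$, and $\gamma^k(J_1)\subset\Sigma^\circ$. Treating these intervals in order, we find that every $\gamma^k$ has the same boundary data as $\gamma$.

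Suppose now that $\gamma$ is of Type II. All the $\gamma^k$ agree with $\gamma$ up to time $-2\pi N$. On $[-T,T]$ they stay within $\alpha/3$ of $\gamma$, and hence in $\Sigma^\circ$. Consider two consecutive indices, named $k$ and $l$ in such a way that $\tau^*g_l=g_k$; this is possible by (\ref{shift}). Then $\tau\gamma^k(t-2\pi)$ is a geodesic of $g_l$ for $-T+2\pi\le t\le T$. By (\ref{per}), it agrees with $\gamma(t)$ for $-T+2\pi\le t\le-2\pi N$. Therefore
\begin{equation}\label{tel}
\gamma^l(t)=\tau\gamma^k(t-2\pi),\qquad -T+2\pi\le t\le T .
\end{equation}

On $[2\pi N-\frac\pi2,T]$ the curve $\gamma$ is outside $B$. So $\gamma^k$ meets no cap there, and it agrees with a geodesic $\tilde\gamma$ of $g$. By (\ref{close}), $\tilde\gamma(2\pi N)\in D(\eta)$, and its offset at that time is at most $3\delta$ in absolute value. Its Clairaut constant has the same sign as that of $\gamma$. Thus Proposition \ref{drift} applies to $\tilde\gamma$, with time origin $2\pi N$ and the same $\tau$. Combining (\ref{per}) for $\tilde\gamma$ with (\ref{tel}), we obtain
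\[
\gamma^l(t)=\tau\tilde\gamma(t-2\pi)=\tilde\gamma(t)=\gamma^k(t)\quad\text{for }t\text{ near }2\pi(N+1).
\]

It remains to check that they do not separate again. Let $n\ge N$ and $t\in[-\frac\pi2,\frac{3\pi}2]$. As long as $\tilde\gamma$ has remained in $\Sigma$, (\ref{per}) shows that
\[
\tilde\gamma(t+2\pi n)=\tau^{n-N}\tilde\gamma(t+2\pi N),
\]
and this point is within $\alpha/3$ of $\tau^n\gamma(t)$. By Proposition \ref{drift} for $\gamma$, it follows that $\tilde\gamma$ leaves $\Sigma$ no later than during the circuit $n=n_+$. By (\ref{miss}), it meets no cap before then. So $\gamma^k$ and $\gamma^l$ both follow $\tilde\gamma$ until it leaves $\Sigma$. This holds for every consecutive pair, so all the $g_k$ have the same boundary data.

Since $\Sigma$ is compact and every $g$-geodesic reaches its open complement within a bounded time, the $g_k$ are nontrapping when $g_*$ is close enough to $g_\circ$. They therefore have the same lens data in the sense of Definition \ref{lens}.

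Finally, suppose that $\Psi:(\Sigma,g_k)\to(\Sigma,g_l)$ is an isometry fixing $\partial\Sigma$, with $k\ne l$. Boundary normal coordinates show that $\Psi$ is the identity near $\partial\Sigma$. The complement $\Omega$ of the caps in $\Sigma^\circ$ is connected, and the two metrics agree there. The set of points of $\Omega$ at which $\Psi$ and $d\Psi$ are both the identity is closed in $\Omega$, and it is open by the exponential map. So $\Psi$ is the identity on $\Omega$, and it maps each cap to itself. On a cap of $g_k$, however, $g_l$ has curvature identically $1$ and $g_k$ does not. This is a contradiction.
\end{proof}

\section{Invisible singularities in the three-dimensional case}

In three dimensions a covector is probed by a circle of geodesics. To hide a singularity we need cancellation along all of them. The surface $\Sigma$ provides this for the covectors normal to it, once it is placed in a three-manifold with suitable focusing in the normal direction. The extra dimension also lets us fill in the holes without trapping any geodesic.

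\begin{theorem}\label{three}
There is a smooth nontrapping metric $G$ with strictly convex boundary on the closed three-dimensional ball $M$, for which the following hold.

(a) There are an open set $\mathcal O\subset M^\circ$ and a nonempty open cone $V\subset T^*\mathcal O\setminus0$ such that every $F_0\in\mathcal E'(\mathcal O)$ with $WF(F_0)\subset V$ is the restriction to $\mathcal O$ of some $F\in\mathcal E'(M^\circ)$ with $IF\in C_c^\infty(\mathcal G)$. In particular, there is a piecewise smooth function with a jump across a surface whose X-ray transform is smooth.

(b) There is a compact set $K\subset M^\circ$ such that, for every $k\in\mathbb N$, $0<\vartheta\le1$ and $C>0$, the estimate
\begin{equation}\label{est}
\|F\|_{H^{-k}}\le C\,\|IF\|_{C^k}^{\vartheta}\,\|F\|_{C^k}^{1-\vartheta}+C\,\|F\|_{H^{-k-1}}
\end{equation}
fails for some smooth $F$ supported in $K$.
\end{theorem}

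We first define the metric. Write points of $S^3$ as $(x\cos y,\sin y)$, with $x\in S^2$ and $|y|\le\pi/2$. For small $\epsilon>0$, let $M=\{y\le2\epsilon\}$. Keep $\Sigma$ and the metric $g$ on $S^2$ from \S4, and choose three smooth functions:
\begin{itemize}
\item a small function $\kappa\ge0$ on $S^2$ whose zero set is exactly $\Sigma$;
\item a cutoff $\zeta(y)$, equal to $0$ for $y\le-1$ and to $1$ for $y\ge-\frac12$;
\item a function $\nu(y)$, equal to $\cos y$ for $y\le\epsilon$, which is positive with $|\nu'/\nu|\le2\epsilon$ on $[0,2\epsilon]$, and has $\nu'(2\epsilon)>0$.
\end{itemize}
Only $\nu$ depends on $\epsilon$. Put
\[
G=dy^2+G_y,\qquad G_y=\nu(y)^2\Big(g_\circ+\zeta(y)\big(e^{2\kappa y}g-g_\circ\big)\Big).
\]
Near the center $y=-\pi/2$ this is the round metric of $S^3$, so $G$ is smooth on $M$. The second fundamental forms of the level sets of $y$ satisfy
\begin{equation}\label{sff}
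\tfrac12\partial_yG_y=\Big(\frac{\nu'}{\nu}+\kappa\Big)G_y\quad\text{for }y\ge-\tfrac12,
\qquad
\tfrac12\partial_yG_y\ge\tfrac12G_y\quad\text{for }y\le-\tfrac12 .
\end{equation}
The inequality holds for small $\alpha$ and $\kappa$ because $\tan\frac12>\frac12$. In particular, $\partial M$ is strictly convex.

\begin{proposition}\label{ball}
For small $\epsilon$, $(M,G)$ is nontrapping.
\end{proposition}

\begin{proof}
Geodesics through the center are radial and leave $M$. The others satisfy
\[
\ddot y=\tfrac12(\partial_yG_y)(\dot x,\dot x),\qquad G_y(\dot x,\dot x)=1-\dot y^2 .
\]
By (\ref{sff}), $\ddot y\ge0$ for $y\le0$, and $\ddot y\ge-2\epsilon$ for $0\le y\le2\epsilon$. While $y$ increases, $\dot y^2$ can therefore decrease by at most $8\epsilon^2$ in total. So if $\dot y>3\epsilon$ at some time, then $\dot y>\epsilon$ from then on, and the geodesic leaves $M$. Applying this in both time directions, we see that a geodesic contained in $M$ for all time has $|\dot y|\le3\epsilon$.

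Suppose that such geodesics exist for a sequence $\epsilon\to0$. Fix $T_1$ larger than the length of every maximal geodesic of $(\Sigma,g)$. Along a subsequence, $y(t)$ converges uniformly on $[0,T_1]$ to a constant $y_*\le0$. Also
\begin{equation}\label{avg}
\int_0^{T_1}\ddot y\,dt\le6\epsilon .
\end{equation}
If $y_*<0$, then (\ref{sff}) bounds $\ddot y$ below by a positive constant, which contradicts (\ref{avg}).

Hence $y_*=0$, and $G_{y(t)}\to g$ in $C^\infty(S^2)$, uniformly in $t$. The curve $x(t)$ and its momentum $\xi(t)$ solve Hamilton's equations for $\frac12|\xi|^2_{G_{y(t)}}$. Along a further subsequence, $x(t)$ therefore converges to a unit speed geodesic $\gamma$ of $(S^2,g)$. By (\ref{sff}), $\ddot y\ge\frac12\kappa(x)-2\epsilon$. So (\ref{avg}) gives $\int_0^{T_1}\kappa(\gamma(t))\,dt=0$. This means that $\gamma([0,T_1])\subset\Sigma$, contrary to the choice of $T_1$.
\end{proof}

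\begin{proof}[Proof of Theorem \ref{three}]
Fix $\epsilon$ as in Proposition \ref{ball}. For small $r<\min(\alpha/3,\epsilon/2)$, let
\[
\mathcal O=\{(x,y):\ \dist(x,P)<r,\ |y|<r\}.
\]
Given $F_0\in\mathcal E'(\mathcal O)$, define
\begin{equation}\label{F}
F_1(x,y)=F_0(x,y)-F_0(-x,-y),\qquad F(x,y)=F_1(x,y)-F_1(R_\alpha x,y).
\end{equation}
Thus $F$ is a signed sum of four copies of $F_0$, supported in four disjoint copies of $\mathcal O$. Let $K$ be the closure of their union. The metric $G$ is round near $K$. The maps between the copies are isometries, and they preserve $dy$ up to sign.

On unit vectors, put $\Lambda=\cos^2y\,(1-\dot y^2)$. Choose a smooth function $\omega=\omega(\Lambda)$ which vanishes for $\Lambda\le\cos^2(\epsilon/2)$ and equals $1$ for $\Lambda\ge1-c_1$, where $c_1>0$. It vanishes near the center of $M$ and is smooth on $SM$. We claim that
\begin{equation}\label{zero}
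I_\omega F=0 .
\end{equation}

By continuity, it suffices to prove this for smooth $F_0$. Consider a geodesic of $G$ at a time when $\omega F\ne0$. Follow the geodesic of
\[
G'=dy^2+\cos^2y\;g
\]
with the same position and velocity. Along it $\Lambda$ is constant and exceeds $\cos^2(\epsilon/2)$, so $|y|<\epsilon/2$. Its projection to $S^2$ is a geodesic $\gamma(s)$ of $g$. In terms of the arclength $s$, the geodesic equations of $G'$ give
\begin{equation}\label{warp}
\frac{ds}{dt}=\frac{\sqrt\Lambda}{\cos^2y},\qquad \frac{d^2}{ds^2}\tan y+\tan y=0,
\end{equation}
just as on the round $S^3$. In particular, $y(s+\pi)=-y(s)$.

Let $J$ be the component of $\gamma^{-1}(\Sigma)$ containing the starting parameter. Both $\kappa$ and $d\kappa$ vanish on $\Sigma$, so $G$ and $G'$ agree to first order on $\Sigma\times(-\epsilon,\epsilon)$. The segment over $J$ is therefore part of the original geodesic of $G$. The function
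\[
b(x,s)=F_1(x,y(s))\cos^2y(s)
\]
satisfies the hypotheses of Proposition \ref{cancel}. By (\ref{warp}), the integral of $\omega F$ over the segment is
\[
\frac{\omega(\Lambda)}{\sqrt\Lambda}\int_J\big(b(\gamma(s),s)-b(R_\alpha\gamma(s),s)\big)\,ds=0 .
\]
Such a segment is determined by any one of its tangent vectors, so two of them are either equal or disjoint in time. Together they cover all times at which $\omega F\neq0$. This proves (\ref{zero}), and hence
\begin{equation}\label{rest}
IF=I_{1-\omega}F .
\end{equation}

On the support of $1-\omega$ we have $1-\sin^2y-\dot y^2\le\Lambda\le1-c_1$. Taking $r^2\le c_1/2$, we obtain
\begin{equation}\label{steep}
\dot y^2\ge c_1/2\quad\text{on the part of }\supp(1-\omega)\text{ over }K .
\end{equation}
Let $V$ be a conic neighborhood of $\pm dy$ over $\mathcal O$, so narrow that no covector in $V$ annihilates a unit vector with $\dot y^2\ge c_1/2$. The corresponding cones over the other three copies have the same property. If $WF(F_0)\subset V$, then (\ref{rest}) and Proposition \ref{wf} show that $IF$ is smooth. For the last assertion of (a), take $F_0=\phi\,\mathbf 1_{\{y>0\}}$, where $\phi\in C_c^\infty(\mathcal O)$ and $\phi(P,0)\ne0$.

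For (b), apply (\ref{F}) to $\phi\cos(\mu y)$, and call the result $F^\mu$. It has the form $\Phi\cos(\mu y)$ for a fixed nonzero smooth function $\Phi$ supported in $K$. As $\mu\to\infty$,
\[
\|F^\mu\|_{H^s}\asymp\mu^s\quad\text{for every }s\in\R,\qquad \|F^\mu\|_{C^k}=O(\mu^k).
\]
By (\ref{steep}), the phases $\pm y$ have no stationary points in $t$ on the support of the integrand in (\ref{rest}). Repeated integration by parts gives $\|IF^\mu\|_{C^k}=O(\mu^{-\infty})$ for every $k$. The left side of (\ref{est}) is therefore comparable to $\mu^{-k}$, while the right side is $O(\mu^{-k-1})$.
\end{proof}

\begin{remark}
It would be interesting to know whether Theorem \ref{two} extends to higher dimensions. Our construction uses the fact that the directions where the choice of half circle changes form a finite set. The drift can then be $R_\alpha$ near one such direction and $R_{-\alpha}$ near its opposite. In a higher-dimensional sphere of directions, a hypersurface separating a region from its antipodal image has a component containing opposite directions, and no such choice of sign is available. A further cancellation would be needed there. The same difficulty arises in extending Theorem \ref{three} beyond dimension three. We also do not know whether the X-ray transform of the metric in Theorem \ref{three} is injective.
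\end{remark}

\end{document}
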